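\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\dfc}{def}

\begin{document}
\title{A Higman theorem for Hilbert--Schmidt stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every computable family of tuples of unitary matrices is certified by a single finite system of polynomial equations with auxiliary unknowns. Multiples of the members extend to arbitrarily good approximate solutions. Conversely, a solution with Hilbert--Schmidt error $\delta$ lies within $C\delta$ of a direct sum of members, where $C$ depends on neither the dimension nor the members involved. We give two applications. The first is a version of Lin's Theorem, with witnesses, which holds for every graph of commutation relations and for every finitely presented group. The second is a right-angled Artin group with a Connes embeddable character that is not a limit of finite-dimensional characters.
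\end{abstract}

\maketitle

\section*{Introduction}

A system of equations is stable if matrices which nearly solve it are near matrices which solve it exactly. For the Hilbert--Schmidt norm this is the matricial tracial stability of Hadwin--Shulman \cite{HS}. Atkinson \cite{At} proved it for the commutation relations prescribed by a pincushion graph and asked about general graphs. Spaas \cite{Sp} extended the result to chordal graphs. Ioana \cite{Io1} showed that it fails for the square, and a stronger form of this failure implies that $C^*(\mb{F}_2\times\mb{F}_2)$ lacks the local lifting property \cite{Io2,Ro}. So even very simple equations may fail to detect the distance to their own solutions. This raises a more basic problem: which sets of matrices can be detected, independently of dimension, by \emph{some} finite system of equations?

We show that, once auxiliary unknowns are allowed, every set that can be listed by an algorithm can be detected (Theorem \ref{main}). More precisely, let $x^{(1)},x^{(2)},\dots$ be a computable sequence of $k$-tuples of unitary matrices, of any sizes. There is one finite system of polynomial equations in unitary unknowns $(x,y)$ with two properties. Each $x^{(j)}$ has multiples which extend to arbitrarily good approximate solutions. Whenever $(x,y)$ solves the system up to an error $\delta$, the tuple $x$ is within $C\delta$ of a direct sum of the $x^{(j)}$. This is a quantitative matrix analogue of Higman's embedding theorem \cite{Hi}, and of the theorem that recursively enumerable sets are Diophantine.

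The closest earlier results come from quantum information. The embedding theorem of Slofstra \cite{Sl} is universal, but it does not turn approximate solutions into exact ones. The robust tests of \cite{MIP,dlS,CVY} do, but they concern particular finite groups and their size grows with the group. Here one system treats infinitely many arbitrary tuples with one constant. Alekseev--Liu--Thom \cite{ALT} recently used property (T) to find exact subalgebras in matrix ultraproducts, which by \cite{Th} yields a non-hyperlinear group. Our proof uses neither \cite{ALT} nor \cite{MIP}.

In Section \ref{stab} we prove that Steinberg groups over finitely presented noncommutative algebras of characteristic $2$ are stable at a linear rate, after an extension of scalars (Theorem \ref{steinberg}). The argument takes place on a coset complex of the kind studied in \cite{EJ,KO}. It is guided by local-to-global proofs of cosystolic expansion \cite{EK,DD} and by the relation between such expansion and stability \cite{CL}. In Section \ref{cert} we encode a counter machine in an algebra. We then certify, in turn, representations of finite groups, signed permutation matrices, and arbitrary unitaries.

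Section \ref{lin} deduces a selective version of Lin's Theorem that is valid for all graphs. Section \ref{raag} shows that an approximation property of traces, which pincushion right-angled Artin groups owe to their stability, fails for some right-angled Artin group.

\section{Preliminaries}

\subsection{Certified families}
The norm $\|a\|_2=\Tr(a^*a)^{1/2}$ is \emph{not} normalized. Our stability estimates are linear, so dividing by $\sqrt{\dim H}$ gives the normalized versions. We view finite-dimensional Hilbert spaces as subspaces of $\ell^2$ and extend operators by zero. Thus the dimension may change slightly when a tuple is corrected, as in the flexible stability of \cite{BL}.

We write $a=b+O(\delta)$ for $\|a-b\|_2=O(\delta)$, and we call $a$ \emph{bounded} if $\|a\|=O(1)$. A bounded $a\colon H\to H'$ is \emph{almost unitary} if $a^*a=1+O(\delta)$ and $aa^*=1+O(\delta)$. It is then within $O(\delta)$ of its \emph{rounding}, the partial isometry obtained by replacing the singular values at least $1/2$ by $1$ and the others by $0$. If two unitaries are $\delta$-close, the projections onto their spaces are $O(\delta)$-close. Any other unitary can then be moved from one space to the other at a cost of $O(\delta)$. We do this without comment.

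\begin{dfn}\label{certdef}
A \emph{system} is a finite set $\mc{R}$ of $*$-polynomials over $\mb{Z}[i]$ in unknowns $x=(x_1,\dots,x_k)$ and $y=(y_1,\dots,y_l)$. For unitaries on a finite-dimensional space $H$ put $\dfc(x,y)=\max_{p\in\mc{R}}\|p(x,y)\|_2$. We say that $\mc{R}$ \emph{certifies} a family of tuples $x^{(j)}\in U(d_j)^k$, $j\geq1$, if the following hold.
\begin{enumerate}
\item For every $j$ and $\varepsilon>0$ there are a multiple $x=x^{(j)}\oplus\dots\oplus x^{(j)}$, on a space $H\neq0$, and unitaries $y$ on $H$ with $\dfc(x,y)\leq\varepsilon\sqrt{\dim H}$.
\item There is a constant $C$ with the following property. For all unitary matrices $x,y$ there is a tuple $x'$, unitarily equivalent to a finite direct sum of members of the family, with $\max_i\|x_i-x_i'\|_2\leq C\dfc(x,y)$.
\end{enumerate}
The family is \emph{computable} if an algorithm, given $j$, returns $d_j$ and the entries of $x^{(j)}$ to any requested precision.
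\end{dfn}

A finitely presented group is \emph{linearly stable} if unitary matrices satisfying its relations up to $\delta$ are always within $O(\delta)$ of a finite-dimensional representation.

\subsection{Two standard tools}

\begin{lem}[\cite{GH,DOT}]\label{gh}
Let $K$ be a compact group and $f\colon K\to U(H)$ a measurable map with $\E\|f(g)f(h)-f(gh)\|_2^2\leq\delta^2$. There is a continuous finite-dimensional representation $\pi$ with $f(g)=\pi(g)+O(\delta)$ in mean square. If the hypothesis holds for every pair $g,h$, then the conclusion holds for every $g$. The constants are absolute.
\end{lem}

\begin{proof}
Define an isometry $V\colon H\to L^2(K,H)$ by $(V\xi)(h)=f(h)\xi$. The right regular representation satisfies $\rho(g)V=Vf(g)+O(\delta)$ in mean square. So the rounding of $\E\rho(g)VV^*\rho(g)^*$ is an invariant projection within $O(\delta)$ of $VV^*$. Let $\pi$ be the restriction of $\rho$ to its range. For the uniform statement, average $f(g)=f(gh)f(h)^*+O(\delta)$ over $h$.
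\end{proof}

A collection of groups with finite generating sets is \emph{uniformly Kazhdan} if, in every unitary representation, a vector moved at most $\delta$ by the generators is within $O(\delta)$ of an invariant vector. We apply this to spaces of Hilbert--Schmidt operators. An operator which intertwines two representations up to $\delta$ on the generators is within $O(\delta)$ of an intertwiner. In particular, representations which are $\delta$-close on the generators are $O(\delta)$-close everywhere.

\section{Stability of Steinberg groups}\label{stab}

\subsection{The complex}
Let $V$ be a vector space of dimension $d$ over a field, and let $T(V)$ be its tensor algebra. For $e\in\mb{Z}/10$ let $X_e\cong V$ be the group of elementary matrices in $GL_{10}(T(V))$ with an entry from $V$ in position $(e,e+1)$. Let $\Lambda$ be the group generated by the $X_e$, subject to all relations which hold in the matrix groups $\langle X_e,X_f\rangle$ and $\langle X_e,X_{e+1},X_{e+2}\rangle$. Congruences below are modulo $10$, and $[x,y]=xyx^{-1}y^{-1}$ for group elements. The next argument is in the style of \cite{KM}.

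\begin{lem}\label{roots}
For integers $i<j$ with $i\not\equiv j$ there are homomorphisms $x_{ij}=x_{i+10,j+10}\colon V^{\otimes(j-i)}\to\Lambda$, with $x_{e,e+1}$ the inclusion of $X_e$, such that
\begin{align}
[x_{ij}(r),x_{jk}(s)]&=x_{ik}(rs)&&\text{if }i\not\equiv k,\label{st1}\\
[x_{ij}(r),x_{kl}(s)]&=1&&\text{if }j\not\equiv k\text{ and }l\not\equiv i.\label{st2}
\end{align}
\end{lem}

\begin{proof}
In degrees $j-i\leq3$ the maps and \eqref{st1} are given. Suppose we have them in degrees less than $D$.

We prove \eqref{st2} in these degrees by induction on the sum of the two degrees. We may take $r,s$ to be pure tensors. If one of the intervals $[i,j]$, $[k,l]$ has an interior point not congruent to any of $i,j,k,l$, split the corresponding element there by \eqref{st1} and apply induction. Otherwise both degrees are at most $3$. In that case either both equal $1$, or the intervals lie modulo $10$ in a common interval of length $3$. So \eqref{st2} is a defining relation.

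In degree $D$ define $x_{ij}(v_1\cdots v_D)$ by \eqref{st1}, splitting at any $m\not\equiv i,j$. Let $m<m'$ be incongruent choices, and let $x,y,z$ be the elements attached to the three resulting pieces. By \eqref{st2}, $x$ commutes with $z$, and $[y,z]$ commutes with $[x,y]$ and $z$. Hence
\[x[y,z]x^{-1}=[[x,y]y,z]=[y,z]\,[[x,y],z],\]
and $[x,[y,z]]=[[x,y],z]$. Congruent choices are compared through a third one, so the definition is independent of $m$.

The splitting argument now extends \eqref{st2} to the new elements, and therefore they are additive in each $v_p$. A scalar can be moved between $v_p$ and $v_{p+1}$ by splitting elsewhere. Thus $x_{ij}$ is defined on $V^{\otimes D}$.
\end{proof}

For nonempty $S\subset\{1,\dots,5\}$ let $G_S\leq\Lambda$ be generated by the $X_e$ with $e\notin2S$. The proof above also applies to the presentation in which one $X_e$ is omitted. There \eqref{st1} and \eqref{st2} give the usual normal form of a unitriangular group. So $G_i$ is a unitriangular matrix group, presented by the defining relations not involving $X_{2i}$, and $G_S=\bigcap_{i\in S}G_i$.

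Each defining relation involves at most two even indices. It follows that $\Lambda$ is the amalgam of $G_1,G_2,G_3$ along their pairwise intersections. Likewise $G_i$ is the amalgam of any three of the groups $G_{\{i,j\}}$, $j\neq i$.

From now on the field is $\mb{F}_q$ with $q$ large. Until \S\ref{stsec}, \emph{implied constants may depend on $d$ but not on $q$}.

\begin{lem}[cf.\ \cite{DJ,EJ}]\label{angle}
Let a group be generated by images $X_e$, $e\in\mb{Z}/10$, of finite $\mb{F}_q$-vector spaces. Suppose that non-adjacent ones commute. For $x\in X_e$ and $y\in X_{e+1}$, suppose that $[x,y]$ is central in $\langle X_e,X_{e+1}\rangle$ and that $[cx,y]=[x,cy]$ for $c\in\mb{F}_q$. Then the group has property (T). Moreover, let $P_e$ be the projection onto the $X_e$-fixed vectors of a unitary representation. The meet of any set of the $P_e$ differs from their product by $O(q^{-1/2})$ in operator norm.
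\end{lem}

\begin{proof}
In an irreducible representation of $\langle X_e,X_{e+1}\rangle$ the commutators are scalars. If they are not all $1$, the $y$ which commute with $X_e$ form a proper subspace, and every other $y$ carries the range of $P_e$ to an orthogonal space. Then $\|P_eP_{e+1}P_e\|\leq1/q$. So in all cases $\|P_eP_f-P_e\wedge P_f\|\leq q^{-1/2}$.

For $Q_e=1-P_e$ this gives $Q_eQ_f+Q_fQ_e\geq-q^{-1/2}(Q_e+Q_f)$. Hence any sum $\Delta$ of distinct $Q_e$ satisfies $\Delta^2\geq\Delta/2$, which gives (T). The product $\Pi$ of the corresponding $P_e$ satisfies $\|\Delta\Pi\|=O(q^{-1/2})$, which gives the last assertion.
\end{proof}

Consider the complex whose simplices of \emph{type} $S$ are the cosets of $G_S$ in $\Lambda$. The group $\Lambda$ is transitive on the simplices of each type. A vertex lies in $q^{O(1)}$ top-dimensional simplices, and $\E[\,\cdot\mid\sigma]$ denotes the average over those containing $\sigma$. We need two properties.

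\smallskip\noindent\textbf{Sampling.} \emph{There is $\lambda=O(q^{-1/2})$ with the following property. Let $\tau,\tau'$ be faces of a random top simplex containing $\sigma$, where the types of $\sigma,\tau,\tau'$ are fixed and disjoint. For any Hilbert space valued function $f(\tau)$, the variance of $\E[f\mid\sigma,\tau']$ is at most $\lambda^2$ times that of $f$.}

\smallskip
This is Lemma \ref{angle} for the right regular representation. It implies a \emph{Poincar\'e inequality}: if $f(\tau)$ and $f'(\tau')$ differ by $\kappa$ in mean square, then both are within $O(\kappa)$ of $\E f$ in mean square.

\smallskip\noindent\textbf{Filling.} \emph{Let $L$ be the part of the link of a vertex spanned by three of the other types. Then $L$ has diameter $O(1)$. Any two paths of length $O(1)$ with the same endpoints are related by $O(1)$ moves $(a,b,c)\leftrightarrow(a,c)$, where $a,b,c$ are vertices, not necessarily distinct, of a simplex of $L$.}

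\smallskip
Indeed, the description of $G_i$ as an amalgam shows that $L$ is connected and simply connected over every field \cite{AH}. The ultraproduct of the complexes $L$ over a sequence of finite fields is the complex $L$ over the ultraproduct field. If there were no uniform bounds, such a complex would be disconnected or contain a non-contractible loop.

\subsection{Connections}

\begin{dfn}
A \emph{connection} on a set of types consists of the following data:
\begin{enumerate}
\item a finite-dimensional Hilbert space $H_a$ for each vertex $a$ of these types;
\item a partial isometry $u_{ab}=u_{ba}^*\colon H_b\to H_a$ for each edge;
\item an action of $\Lambda$ by unitaries $H_a\to H_{ga}$ which preserves $u$.
\end{enumerate}
We put $u_{aa}=1$. The \emph{defect} is the maximum of $\|u_{ab}u_{bc}-u_{ac}\|_2$ over all $a,b,c$ in a common simplex.
\end{dfn}

If an operator is constructed canonically from $u$ and a simplex, its Hilbert--Schmidt norm depends only on the type of the simplex. A mean square bound for it is therefore a bound at every simplex. We refer to this as \emph{symmetry}. The \emph{transport} along a path is the product of the $u_{ab}$ along it.

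\begin{lem}\label{transport}
Let $L$ be as in the filling property. Suppose that operators $w_a$ on $H_a$ satisfy $u_{ab}w_b=w_au_{ab}+O(\kappa)$ and $(u_{ab}u_{bc}-u_{ac})w_c=O(\kappa)$ on every simplex of $L$. If $U,U'$ are transports along paths in $L$ of length $O(1)$ from $b$ to $a$, then
\[Uw_b=w_aU+O(\kappa),\qquad (U-U')w_b=O(\kappa).\]
\end{lem}

\begin{proof}
The first estimate telescopes. For a single move, use it to bring $w$ next to the place where the paths differ. Only $O(1)$ moves are needed.
\end{proof}

Fix $o\in L$ and let $g_a\colon H_o\to H_a$ be the transport along a shortest path. If $u$ has defect $\delta$, the case $w=1$ shows that the $g_a$ are almost unitary and that $u_{ab}=g_ag_b^*+O(\delta)$. These maps depend on choices. The next lemma replaces them by a canonical object.

Fix a simplex $\sigma$ and two further types. Let $a$ and $b$ range over the vertices of these two types in the link of $\sigma$, and let $v_{ab}\colon H_b\to H_a$ be contractions attached to the edges. Let $\mc{K}$ be the space of sections $a\mapsto\xi(a)\in H_a$, with squared norm $\E\|\xi(a)\|^2$. Put $(T\eta)(a)=\E[v_{ab}\eta(b)\mid\sigma,a]$ and $A=TT^*$. Let $P$ be the spectral projection of $A$ for $[1/2,1]$. For an operator $Z$ with values in $\mc{K}$, we write $Z(a)$ for $Z$ followed by evaluation at $a$.

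\begin{lem}\label{spectral}
Suppose that $\Tr(1-v_{ab}^*v_{ab})=O(\delta^2)$ and $v_{ab}=g_ag_b^*+O(\delta)$, where the $g_a,g_b$ are almost unitary contractions with a common domain. Define $J$ by $J(a)=g_a$. Then the operators $P(a)$ are bounded, and
\[P=JJ^*+O(\delta),\qquad\Tr((1-A)P)=O(\delta^2).\]
\end{lem}

\begin{proof}
Let $A_0$ be the operator $A$ for scalar sections and $v=1$. It has norm at most $\lambda^2$ on functions of mean zero. Expanding over closed paths gives $\|A^m(a)\|^2\leq1+q^{O(1)}\lambda^{4m}$. This is at most $2$ for some $m=O(1)$, and then $\|P(a)\|\leq2^{m+1}$.

Put $\varphi(a)=g_a^*P(a)$. Replacing $v_{ab}$ by $g_ag_b^*$ in $PA=AP$ gives $\varphi A=A_0\varphi+O(\delta)$ in mean square. So $\varphi_0=\varphi-\E\varphi$ satisfies
\[\tfrac12\|\varphi_0\|_2\leq\|\varphi_0A\|_2\leq\lambda^2\|\varphi_0\|_2+O(\delta).\]
Since $\E\varphi=J^*P$, we obtain $P=JJ^*P+O(\delta)$. On the other hand,
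\begin{align*}
\Tr(J^*(1-A)J)&\leq\E\big(\|g_a\|_2^2+\|g_b\|_2^2-2\operatorname{Re}\Tr(g_a^*v_{ab}g_b)\big)\\
&=\E\big(\|g_a-v_{ab}g_b\|_2^2+\Tr(g_b^*(1-v_{ab}^*v_{ab})g_b)\big)=O(\delta^2).
\end{align*}
Thus $(1-P)J=O(\delta)$, and so $P=JJ^*+O(\delta)$. Finally, $(1-A)^{1/2}P=(1-A)^{1/2}JJ^*+O(\delta)=O(\delta)$.
\end{proof}

\begin{lem}\label{extend}
A connection on $\{1,2,3\}$ with defect $\delta$ extends to a connection on all five types with defect $O(\delta)$.
\end{lem}

\begin{proof}
Let $a$ have type $4$ or $5$. Apply Lemma \ref{spectral} to the types $1,2$ in its link, with $v=u$ and with the transports $g_c$ in the part of the link of types $1,2,3$. Let $H_a$ be the range of $P$. For $c$ of type $1$, $2$ or $3$ put $u_{ca}=\E[u_{cx}P(x)\mid a,c]$, where $x$ has type $1$.

Then $u_{ca}=g_cJ^*|_{H_a}+O(\delta)$ in mean square, and $J^*|_{H_a}$ is almost unitary. By symmetry, every $u_{ca}$ is almost unitary and $u_{c'c}u_{ca}=u_{c'a}+O(\delta)$.

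For an edge $ab$ of type $\{4,5\}$ put $u_{ab}=\E[u_{ax}u_{xb}\mid a,b]$. The function $c\mapsto u_{ac}u_{cb}$ changes by $O(\delta)$ along the edges of the link of $ab$. By the Poincar\'e inequality and symmetry, it equals $u_{ab}+O(\delta)$. It remains to round the new maps.
\end{proof}

\subsection{Reducing the defect}
We now replace the space at each vertex by the space of nearly parallel sections over its link. The main point is that, up to a small error, every nearly parallel section over the link of an edge extends to the links of its endpoints.

\begin{prop}\label{smooth}
Let $0<\eta<1/6$, and let $q$ be large in terms of $\eta$ and $d$. Let $u$ be a connection on all five types with defect $\delta$. Then there is a connection $u'$ on $\{1,2,3\}$ with defect $O(\eta^{1/4}\delta)$. There are also equivariant contractions $\Phi_x\colon H_x'\to H_x$ for which $\Phi_x^*\Phi_x-1$, $\Phi_x\Phi_x^*-1$ and $u_{xy}\Phi_y-\Phi_xu'_{xy}$ are $O(\eta^{-1/2}\delta)$. The constants do not depend on $\eta$.
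\end{prop}

\begin{proof}
The letters $a,b$ denote vertices of types $4,5$. With $c_i$ of type $i$, put
\[v_{ab}=\frac14\Big(u_{ab}+\sum_{i=1}^3\E[u_{ac_i}u_{c_ib}\mid a,b]\Big).\]
This is an average of transports $U=u_{ab}+O(\delta)$. Since $u$ consists of partial isometries, $\Tr(1-U^*U)=O(\delta^2)$. Hence $1-v_{ab}^*v_{ab}=\E(1-U^*U)+\E|U-v_{ab}|^2$ has trace $O(\delta^2)$.

So Lemma \ref{spectral} applies to every simplex $\sigma$ with type in $\{1,2,3\}$, using $g_a=u_{ax}$ and $g_b=u_{bx}$ for a vertex $x\in\sigma$. We obtain $\mc{K}_\sigma,T_\sigma,A_\sigma,P_\sigma$. Let $P_\sigma^t$ be the spectral projection of $1-A_\sigma$ for $[0,t]$.

\smallskip\noindent\textbf{Step I: restriction.}
For $x\in\sigma$ let $\rho\colon\mc{K}_x\to\mc{K}_\sigma$ be the restriction map. Then $R=\rho P_x$ is bounded. We claim that
\begin{equation}\label{res}
A_\sigma R=RA_x+O(\lambda\delta),\quad R^*R=P_x+O(\lambda\delta),\quad RR^*=P_\sigma+O(\delta).
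\end{equation}
Sampling in the link of $xa$ gives
\[\E_\sigma\|(T_\sigma\rho-\rho T_x)\xi\|^2\leq\lambda^2(\|\xi\|^2-\|T_x\xi\|^2),\]
and likewise for the adjoints. Together these give $\E_\sigma\|(A_\sigma\rho-\rho A_x)\xi\|^2\leq4\lambda^2\langle(1-A_x)\xi,\xi\rangle$. Summing over a basis of the range of $P_x$ proves the first estimate.

The function $P_x(a)^*P_x(a)$ has mean $P_x$ and, by Lemma \ref{spectral}, variance $O(\delta^2)$. Its conditional mean given $\sigma$ is $R^*R$, so sampling proves the second estimate. The third follows from $R=J_\sigma J_x^*+O(\delta)$.

\smallskip\noindent\textbf{Step II: the sections which do not extend.}
Let $\sigma=xy$ be an edge, let $\lambda\leq t\leq1/2$, and put $\kappa=\sqrt t\,\delta$. Set
\[\zeta_y=(1-RR^*)P_\sigma^t.\]
Our aim in this step and the next is
\begin{equation}\label{onto}
\|\zeta_y\|_2=O(t^{1/4}\delta).
\end{equation}
The operators $\zeta_y(a)$ are bounded. By \eqref{res} we have $\zeta_y=O(\delta)$ and $R^*\zeta_y=O(\lambda\delta)$. Also $(1-A_\sigma)\zeta_y=\zeta_y(1-A_\sigma)+O(\lambda\delta)$, so $\Tr(\zeta_y^*(1-A_\sigma)\zeta_y)=O(\kappa^2)$.

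Put $\zeta_y(b)=(T_\sigma^*\zeta_y)(b)$. For an edge $ab$ in the link of $\sigma$ and a contraction $U\colon H_b\to H_a$, let
\[e(U)=\|\zeta_y(a)\|_2^2+\|\zeta_y(b)\|_2^2-2\operatorname{Re}\Tr(\zeta_y(a)^*U\zeta_y(b)).\]
This is affine in $U$. It dominates both $\|\zeta_y(a)-U\zeta_y(b)\|_2^2$ and $\|U^*\zeta_y(a)-\zeta_y(b)\|_2^2$. By symmetry, $e(v_{ab})=\Tr(\zeta_y^*(1-A_\sigma)\zeta_y)$.

Let $c$ have the remaining type in $\{1,2,3\}$. It follows that $e(u_{ab})$ and $e(\E[u_{ac}u_{cb}\mid a,b])$ are $O(\kappa^2)$. By sampling, conditioning on $\sigma$ as well changes the last average by $O(\lambda\delta)$, and so changes $e$ by $O(\lambda\delta^2)$. By symmetry, $e(u_{ac}u_{cb})=O(\kappa^2)$ for every triangle $abc$ in the link of $\sigma$.

The number $e(u_{ac}u_{cb})$ is the sum of the squared norms of
\[u_{ca}\zeta_y(a)-u_{cb}\zeta_y(b),\qquad(1-u_{ac}u_{ca})\zeta_y(a),\qquad(1-u_{bc}u_{cb})\zeta_y(b).\]
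Define $\zeta_y(c)=\E[u_{ca}\zeta_y(a)\mid\sigma,c]$. The Poincar\'e inequality in the link of $\sigma\cup\{c\}$ now gives
\begin{equation}\label{flat}
u_{ij}\zeta_y(j)=\zeta_y(i)+O(\kappa)\qquad(i,j\in\{a,b,c\}).
\end{equation}
The same estimates hold with $v_{ab},v_{ab}^*$ in place of $u_{ab},u_{ba}$.

\smallskip\noindent\textbf{Step III: averaging over $y$.}
Fix $x$, and let $L$ be the part of its link spanned by the types of $a,b,c$. For a vertex $i$ of $L$ put
\[w_i=\E[\zeta_y(i)\zeta_y(i)^*\mid x,i].\]
By sampling, we change $w_i$ by only $O(\lambda\delta)$ if we also condition on a simplex of $L$ containing $i$. So we can average \eqref{flat} over the vertices $y$ compatible with a given triangle. This shows that $w$ satisfies the hypotheses of Lemma \ref{transport}. It also shows that $(v_{ab}-u_{ab})w_b$ and $(v_{ab}^*-u_{ba})w_a$ are $O(\kappa)$. Furthermore, let $\tau\ni i$ be a simplex of $L$, and let $X$ be a bounded operator not depending on $y$. Then
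\begin{equation}\label{weight}
\E\big[\|X\zeta_y(i)\|_2^2\mid x,\tau\big]\leq\|X\|_2\big(\|Xw_i\|_2+O(\kappa)\big).
\end{equation}

For the rest of this step, $g_i$ denotes the transport in $L$ from a base point $o$, and $J\colon H_o\to\mc{K}_x$ is the corresponding operator. By Lemma \ref{transport}, the operators $X=1-g_ag_a^*$ and $X=g_a^*u_{ab}-g_b^*$ satisfy $X=O(\delta)$ and $Xw=O(\kappa)$. By \eqref{flat} and \eqref{weight}, both $(1-g_ag_a^*)\zeta_y(a)$ and $g_a^*\zeta_y(a)-g_b^*\zeta_y(b)$ are $O(\sqrt{\kappa\delta})$ in mean square. Put $m_y=\E[g_a^*\zeta_y(a)\mid x,y]$. The Poincar\'e inequality in the link of $xy$ gives, in mean square over $y$,
\begin{equation}\label{split}
\zeta_y=\rho Jm_y+O(\sqrt{\kappa\delta})=RJm_y+\rho fm_y+O(\sqrt{\kappa\delta}),\quad f:=(1-P_x)J.
\end{equation}

By Lemma \ref{spectral}, $f=O(\delta)$ and the $f(a)$ are bounded. By Lemma \ref{transport}, $v_{ab}^*g_aw_o=g_bw_o+O(\kappa)$ and $v_{ab}g_bw_o=g_aw_o+O(\kappa)$. Hence
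\[\|fw_o\|_2\leq2\|(1-A_x)Jw_o\|_2=O(\kappa).\]
Since $g_a^*w_a=w_og_a^*+O(\kappa)$, we may apply \eqref{weight} to $X=f(a)g_a^*$. It shows that $f(a)g_a^*\zeta_y(a)$, and hence $f(a)m_y$, is $O(\sqrt{\kappa\delta})$ in mean square. So the term $\rho fm_y$ in \eqref{split} can be dropped.

Now pair \eqref{split} with $\zeta_y$, and use $R^*\zeta_y=O(\lambda\delta)$ and $\|m_y\|_2\leq\|\zeta_y\|_2$. We get $\|\zeta_y\|_2=O(\sqrt{\kappa\delta})$, which is \eqref{onto}.

\smallskip\noindent\textbf{Step IV: the new connection.}
Put $\gamma=\sqrt\lambda\leq\eta/2$. By Lemma \ref{spectral}, $1-A_\sigma$ has $O(\delta^2/\eta)$ eigenvalues in $[\eta/2,3\eta]$. Choose $t\in[\eta,2\eta]$ so that, for all types of $\sigma$, only $O(\gamma\delta^2/\eta^2)$ eigenvalues lie within $\gamma$ of $t$. Reading the first estimate of \eqref{res} in eigenbases, we find
\[P_\sigma^tR-RP_x^t=O\big((\lambda/\gamma+\sqrt\gamma/\eta)\delta\big).\]
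For large $q$ this is $O(\varepsilon)$, where $\varepsilon=\eta^{1/4}\delta$.

Let $H_\sigma'$ be the range of $P_\sigma^t$. For $\sigma=xy$ put $R_x=P_\sigma^t\rho P_x^t=\rho P_x^t+O(\varepsilon)$. By \eqref{res} and \eqref{onto}, the map $R_x\colon H_x'\to H_\sigma'$ is unitary up to $O(\varepsilon)$, and so is $R_y$. Let $u'_{xy}$ be the rounding of $R_x^*R_y$. By symmetry,
\begin{equation}\label{glue}
P_x^t(a)u'_{xy}=P_y^t(a)+O(\varepsilon)
\end{equation}
for every $a$ in the link of $xy$. So $P_x^t(a)(u'_{xy}u'_{yz}-u'_{xz})=O(\varepsilon)$ for every $a$ in the link of a triangle $xyz$. Multiply by $P_x^t(a)^*$, average over $a$, and use the second estimate of \eqref{res}. This shows that $u'$ has defect $O(\varepsilon)$.

Finally, let $J_x(a)=u_{ax}$ and $\Phi_x=J_x^*|_{H_x'}$. Lemma \ref{spectral} gives $P_x^t=J_xJ_x^*+O(\eta^{-1/2}\delta)$. Together with \eqref{glue}, this proves the assertions about $\Phi$.
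\end{proof}

\begin{cor}\label{kms}
For $q$ large in terms of $d$, the group $\Lambda$ is linearly stable.
\end{cor}

\begin{proof}
Fix $\eta$, and then $q$, so that Lemma \ref{extend} followed by Proposition \ref{smooth} halves the defect. Constants may now depend on $q$.

Suppose we are given unitaries satisfying the relations up to $\delta$. Lemma \ref{gh} provides nearby representations $\pi_i$ of the finite groups $G_1,G_2,G_3$. Averaging the identity over $G_{\{i,j\}}$ and rounding gives intertwiners $u_{ij}=1+O(\delta)$. These induce a connection on $\{1,2,3\}$ with defect $O(\delta)$.

Iterating, we get connections with defects $O(2^{-n}\delta)$. Use the maps $\Phi$ to place the three spaces at the base triangle successively in $\ell^2$. Then $\pi_i(g)$ and $u_{ij}$ change by $O(2^{-n}\delta)$ at step $n$. In the limit the spaces are finite-dimensional, the $u_{ij}$ are unitary, and $u_{12}u_{23}=u_{13}$. So we have representations of $G_1,G_2,G_3$ on one space which agree on the intersections. They define the required representation of $\Lambda$.
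\end{proof}

\subsection{Imposing the relations of an algebra}\label{stsec}
The Steinberg group $\St_{10}(\mc{A})$ of a unital ring $\mc{A}$ is generated by symbols $x_{ij}(r)$, with $i\neq j$ in $\mb{Z}/10$ and $r\in\mc{A}$. They are additive in $r$ and satisfy \eqref{st1} and \eqref{st2}.

\begin{thm}\label{steinberg}
Let $\mc{A}_0$ be a finitely presented unital algebra over the field with two elements. Let $\mc{A}=\mb{F}_q\otimes\mc{A}_0$, where $q$ is a sufficiently large power of $2$. Then $\St_{10}(\mc{A})$ is finitely presented and linearly stable.
\end{thm}

\begin{proof}
Choose a presentation with relations of degree at most $2$. Let $V$ have as a basis the generators and one more letter $t$. Map $T(V)$ onto $\mc{A}$ with $t\mapsto1$, and let $V_0$ be the kernel of this map on $V\oplus V^{\otimes11}$. On the latter space put $x_e(r+r')=x_{e,e+1}(r)x_{e,e+11}(r')$. Let $N$ be the normal closure in $\Lambda$ of the finite groups $x_e(V_0)$.

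Consider the positive degree part of $T(V)$ modulo the ideal generated by $V_0$. In it $t^{10}$ is a unit element, $t$ is central, and the homogenized relations of $\mc{A}$ hold. Hence each of its components, for the grading modulo $10$, maps bijectively onto $\mc{A}$. By \eqref{st1}, the root elements attached to this ideal lie in $N$. Therefore $\Lambda/N\cong\St_{10}(\mc{A})$.

The fibre product $\{(g,h)\in\Lambda^2:gN=hN\}$ is generated by the ten groups
\[\{(x_e(r+s),x_e(r)):r\in V,\ s\in V_0\}.\]
By Lemma \ref{roots} they satisfy the hypotheses of Lemma \ref{angle}. So the fibre product has property (T).

Now take a $\delta$-approximate representation of $\Lambda/N$. By Corollary \ref{kms} it is $O(\delta)$-close to a representation $\pi$ of $\Lambda$. The generators of the fibre product, acting by $\xi\mapsto\pi(g)\xi\pi(h)^*$, move the identity by $O(\delta)$. Hence there is an invariant $\xi=1+O(\delta)$. Its range is fixed by $N$, so the projection onto the $N$-fixed vectors is $1+O(\delta)$. Restrict $\pi$ to these vectors.
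\end{proof}

\section{Certifying computable families}\label{cert}

In this section the implied constants may depend on the family under discussion.

\subsection{Representations of finite groups}

\begin{lem}\label{machine}
Let $g^{(j)}$ be a computable sequence of $k$-tuples of permutations of the sets $\Omega_j=\{0,\dots,n_j-1\}$. There is a finitely presented algebra $\mc{A}_0$ over the field with two elements, with units $r_1,\dots,r_k$, such that the following hold for $\mc{A}=\mb{F}_q\otimes\mc{A}_0$.
\begin{enumerate}
\item In any finite quotient of $\mc{A}$, the $r_i$ lie in a unital subalgebra which is a product of matrix algebras over $\mb{F}_q$. In each factor, $r$ is either trivial or some $g^{(j)}$, extended by the identity.
\item For each $j$ there is a finite module on which $r$ acts as $g^{(j)}$, extended by the identity.
\end{enumerate}
\end{lem}

\begin{proof}
Counter machines compute all recursive functions \cite{Mi}. We use $c$ counters with values in $\{0,\dots,m-1\}$. They can be incremented, decremented, and tested for the values $0$ and $m-1$. A run dies if a counter overflows. Put $g_0^{(j)}=\mathrm{id}$. For $0\leq i\leq k$, machine $i$ starts with $\omega$ in the first counter and $0$ in the others, and does the following.
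\begin{enumerate}
\item[(a)] It moves $\omega$, one unit at a time, to the second counter.
\item[(b)] It finds the exponent $j$ of $2$ in $m-1$. It dies unless $m$ is odd and $m>1$.
\item[(c)] It computes $n_j$ and all values of $g_0^{(j)},\dots,g_k^{(j)}$, without using $\omega$.
\item[(d)] If $\omega\in\Omega_j$, it repeats the computation of $g_i^{(j)}(\omega)$, and halts with this value in the first counter and $0$ in the others. Otherwise it dies.
\end{enumerate}
For a given $m$, either every run dies, or all the machines succeed on all of $\Omega_j$. For a given $j$, the latter happens for some odd $m$.

The algebra has a central unit $\theta$. For each counter $l$ it has units $S_l,L_l$ and an idempotent $e_l$, subject to
\[L_lS_l=\theta S_lL_l,\qquad e_l(L_l-1)=(L_l-1)e_l=0,\qquad L_l-1+e_l\text{ is invertible}.\]
Generators belonging to different counters commute. We represent the increment, the decrement and the two tests by $(1-e_l)S_l$, $S_l^{-1}(1-e_l)$, $e_l$ and $S_l^{-1}e_lS_l$. One step of machine $i$ is then a matrix $T_i$, indexed by control states, with no transition out of the halting state.

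Adjoin a row $Y_i$ of generators with the relation $Y_i=h+Y_iT_i$, where the row $h$ selects the halting state. Let $\iota$ be the column with $e_2\cdots e_c$ at the initial state and zeros elsewhere. Put $r_i=1+Y_i\iota-Y_0\iota$, and adjoin inverses of the $r_i$.

Consider a finite module and extend scalars. Then $e_l$ is the spectral projection of $L_l$ for the eigenvalue $1$. Split the module according to the eigenvalue $\vartheta$ of $\theta$, of order $m$ say, and according to which of the $L_l$ have their eigenvalues in $\langle\vartheta\rangle$.

Suppose that all of them do. Then the elements $S^ae_1\cdots e_cS^{-b}$, for $a,b\in\{0,\dots,m-1\}^c$, are matrix units whose diagonal terms sum to $1$. The matrix $T_i$ acts on them as the machine does. Hence $T_i^n\iota=0$ for large $n$, and $Y_i\iota=\sum_nhT_i^n\iota$ is the input--output matrix of the machine.

On the other summands some $e_l$ vanishes. If this happens for some $l\geq2$, then $\iota=0$. If it happens only for $l=1$, then step (a) continues until the second counter overflows. In both cases $Y_i\iota=0$. The matrix units attached to each $m$ are defined over $\mb{F}_q$ and lie in the image of $\mc{A}$. Applying this to the regular module of a finite quotient proves (1).

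For (2), take $\vartheta$ of a suitable order $m$. Let the $S_l$ be cyclic shifts, and the $L_l$ the corresponding diagonal matrices, on the $\mb{F}_q(\vartheta)$-space with basis $(\mb{Z}/m)^c$. Let $Y_i$ send a configuration to its final counter values if the run from it halts, and to $0$ otherwise.
\end{proof}

Let $K_j$ be a computable sequence of finite groups with marked $k$-tuples $g^{(j)}$. For a finite set $I$ put $K_I=\prod_{j\in I}K_j$ and $g_i^I=(g_i^{(j)})_{j\in I}$.

\begin{prop}\label{finite}
Suppose that the tuples $g^I$ generate the groups $K_I$ and make them uniformly Kazhdan. Then there is a system with the following properties.
\begin{enumerate}
\item For every representation $\pi$ of any $K_j$, a multiple of $\pi(g^{(j)})$ extends to an exact solution.
\item If $\dfc(x,y)\leq\delta$, then $x=\pi(g^I)+O(\delta)$ for a representation $\pi$ of some $K_I$.
\end{enumerate}
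\end{prop}

\begin{proof}
Embed $K_j$ in an alternating group, and write each $g_i^{(j)}$ as a commutator of two permutations. Lemma \ref{machine}, applied to these permutations, gives units $r_i,r_i'$ of $\mc{A}$. By Theorem \ref{steinberg} we may assume that $\Sigma=\St_{10}(\mc{A})$ is linearly stable. Let $h_i\in\Sigma$ be the commutator of the standard lifts of $\operatorname{diag}(r_i,r_i^{-1},1,\dots)$ and $\operatorname{diag}(r_i',1,r_i'^{-1},\dots)$. It lifts $\operatorname{diag}([r_i,r_i'],1,\dots,1)$.

In a finite-dimensional representation of $\Sigma$ the root subgroups have finite image, since they have exponent $2$. By \eqref{st1} their kernels are all given by one ideal. So the representation factors through the Steinberg group of a finite quotient of $\mc{A}$. For a product of matrix algebras over $\mb{F}_q$, the map $\St_{10}\to GL_{10}$ is injective. This follows from $K_2(\mb{F}_q)=0$, Morita invariance, and injective stability \cite{Mil,vdK}. By Lemma \ref{machine}(1), the $h_i$ therefore act as the $g_i^I$ do in a representation of some $K_I$. By Lemma \ref{machine}(2), for each $j$ the regular representation of some finite quotient of $\Sigma$ yields, in this way, a multiple of the regular representation of $K_j$.

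As auxiliary unknowns take four copies of the generators of $\Sigma$, with their relations. Let $\alpha_i,\beta_i,\mu_i,\nu_i$ be the four copies of $h_i$. Add the relations
\[\alpha_i=\mu_ix_i,\qquad\beta_i=x_i\nu_i,\]
and require $x_i,\mu_{i'},\nu_{i''}$ to commute pairwise for all $i,i',i''$. For (1), place $x,\mu,\nu$ on three tensor factors. The tensor product of $\pi$ with a multiple of the regular representation is again such a multiple, so $\alpha$ and $\beta$ also come from $\Sigma$.

For (2), we may replace $\alpha,\beta,\mu,\nu$ by representations of one group $K_I$. The pairs $(\mu,\nu)$, $(\alpha,\nu)$ and $(\mu,\beta)$ commute up to $O(\delta)$ on the generators, and hence everywhere. By Lemma \ref{gh}, the maps $\alpha\nu$ and $\mu\beta$ are uniformly $O(\delta)$-close to representations. They agree up to $O(\delta)$ on the generators, and hence everywhere. So
\[f(g):=\mu(g)^*\alpha(g)=\beta(g)\nu(g)^*+O(\delta)\]
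commutes with every $\mu(h)$ up to $O(\delta)$. Consequently
\[f(g)f(h)=\mu(h)^*f(g)\alpha(h)+O(\delta)=f(gh)+O(\delta).\]
Since $f(g_i^I)=x_i+O(\delta)$, another application of Lemma \ref{gh} finishes the proof.
\end{proof}

\subsection{Signed permutations}\label{signed}
Let $K(N)$ be the group of $N\times N$ matrices generated by $\Alt(N)$ and the diagonal sign matrices of determinant $1$. We take $N$ large. The action on $\mb{C}^N$, which we call \emph{natural}, is irreducible. Let $Z$ be a set of $4\lfloor N/8\rfloor$ points, and let $z$ be the sign matrix which is $-1$ exactly on $Z$. Every sign matrix in $K(N)$ is a product of four conjugates of $z$. We combine this with two known results.

By Kassabov \cite{Ka}, the groups $\Alt(N)$ are uniformly Kazhdan for generating sets of bounded size. Adding $z$, the same holds for the groups $K(N)$.

By Caprace--Kassabov \cite{CK}, some finitely presented group with property (T) maps onto $\Alt(N)$ for infinitely many $N$. Call these $N$ \emph{special}. That group maps onto every finite product of such alternating groups of distinct degrees. Adding $z$ to the images of its generators, we get tuples in the groups $K(N)$ which make all these products of the $K(N)$ uniformly Kazhdan.

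In both cases suitable tuples can be found by search. We call them \emph{Kazhdan generators}.

\begin{prop}\label{perm}
Every computable family of tuples of signed permutation matrices is certified by a system.
\end{prop}

\begin{proof}
List each member infinitely often. Choose special $N_1<N_2<\cdots$ with $d_j/N_j\to0$, and put $K_j=K(N_j)$. In $K_j$ mark the following elements:
\begin{itemize}
\item the Kazhdan generators, including $z$;
\item an even number of copies of $x^{(j)}$, extended by the identity on the $O(d_j)$ remaining points;
\item a sign matrix $e$ which is $-1$ on these remaining points and on at most one more;
\item a sign matrix $z'$ which is $-1$ exactly on half of $Z$;
\item an involution $a$ with support $Z$, and an involution $u$ exchanging $Z$ with a disjoint set.
\end{itemize}
To the system of Proposition \ref{finite} add the relation $e=1$ and
\begin{equation}\label{nat}
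(z'-1)(1+z)=0,\qquad(a-1)(1+z)=0,\qquad uz+zu=0.
\end{equation}
The natural representation of $K_j$ satisfies these relations with normalized error tending to $0$. This gives condition (1) of Definition \ref{certdef}.

We claim that, for a small absolute $\varepsilon$, an irreducible representation $\pi$ of $K_I$ satisfying \eqref{nat} up to $\varepsilon\sqrt{\dim\pi}$ is the natural representation of one factor. This implies condition (2). Indeed, in the representation given by Proposition \ref{finite}, the other irreducible summands then have total dimension $O(\delta^2)$. By the relation $e=1$, so do the remaining points.

To prove the claim, observe that the third relation makes the normalized trace of $\pi(z)$ at most $\varepsilon$ in absolute value. Every even sign matrix supported on $Z$ is a product of two $\Alt(Z)$-conjugates of $z'$, simultaneously in all factors. By the first relation and averaging, the vectors fixed by all these sign matrices make up a proportion at least $1/2-O(\varepsilon)$ of $\pi$.

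A character of the sign subgroup is given by subsets $B_j$ of sizes $s_j\leq N_j/2$. The characters occurring in $\pi$ form one orbit, with equal multiplicities. Such a character is trivial on the even signs supported on $Z$ only if each $B_j$ misses $Z$ or contains it. If $\sum s_j\geq2$, this has probability less than $1/3$. If $\sum s_j=0$, then $\pi(z)=1$. So $\sum s_j=1$.

Thus $\pi$ is induced from the stabilizer of a point in one factor $j$. The fibre is an irreducible representation $\pi_0$ of $\Alt(N_j-1)\times\prod_{j'\neq j}\Alt(N_{j'})$. Read the second relation on the fibres outside $Z$. It shows that $\pi_0$ is within $O(\varepsilon)$ of $1$, in the normalized norm, on elements with the cycle type of $a$.

By Liebeck--Shalev \cite{LS}, a nontrivial conjugacy class $\mc{C}$ of a nonabelian finite simple group $G$ satisfies $\mc{C}^n=G$ whenever $n\geq c\log|G|/\log|\mc{C}|$, with $c$ absolute. For our cycle type this ratio is bounded. So $\pi_0$ is uniformly $O(\varepsilon)$-close to $1$. It has an invariant vector and is therefore trivial.
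\end{proof}

\subsection{Main result}

\begin{thm}\label{main}
Every computable family of tuples of unitary matrices is certified by a system.
\end{thm}

\begin{proof}
We may assume that $x^{(j)}\in SO(D_j)^k$ with all $D_j$ large. Indeed, to a unitary $A+iB$, with $A,B$ real, attach the orthogonal matrices
\[X=\begin{pmatrix}A&-B\\B&A\end{pmatrix},\qquad J_0=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad Z_0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\]
and take a large even number of copies. A multiple of $A+iB$ is recovered from the relation $2x=X+Z_0XZ_0+i(X-Z_0XZ_0)J_0^*$. We also list each member infinitely often. The plan is to use signed permutations to test that one more unknown is a table of a representation of $SO(D_j)$.

\smallskip\noindent\textbf{Step I: the system.}
Fix $j$ and drop it from the notation. Let $s_1,\dots,s_n$ be Kazhdan generators of $K(D)\leq SO(D)$, with $n$ independent of $j$. Partition $SO(D)$ into a large number $Q$ of cells, of equal measure and of diameter at most $1/j$ in operator norm. Write $[Q]$ for the set of cells. For independent Haar distributed $g,h$, let $\mu$ be the joint distribution of the cells of
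\begin{equation}\label{query}
g,\quad h,\quad gh,\quad s_1g,\dots,s_ng,\quad x_1^{(j)}g,\dots,x_k^{(j)}g.
\end{equation}
We take the cells to be images of small cubes under a measure preserving parametrization by Euler angles, so that $\mu$ is computable. Its marginals are uniform.

Mix $\mu$ slightly with the uniform distribution and approximate. This gives a rational distribution $\nu\geq\mu/2$ with uniform marginals, within $1/j$ of $\mu$ in total variation. For a suitable $Q'\geq Q$ there are then permutations of $[Q]\times[Q']$, one for each entry of \eqref{query}, whose first coordinates have joint distribution $\nu$. Call them $t_1,t_2,t_3,t_l',t_i''$.

Choose distinct special $N_j$, and put
\[H_j=\mb{C}^{N_j}\otimes\mb{C}^Q\otimes\mb{C}^{Q'}\otimes\mb{C}^D\otimes\mb{C}^D.\]
On $H_j$ consider the following signed permutations:
\begin{itemize}
\item Kazhdan generators on each of the five factors, those on the fourth being the $s_l$;
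\item the permutations $t$, and the map $c(\omega,\omega')=(\omega,\omega'+\omega\bmod Q')$, on the second and third factors;
\item the flip $F$ of the last two factors.
\end{itemize}
Certify this family by Proposition \ref{perm}. Add unknowns $W,x_1,\dots,x_k$, and write $W_t=t^*Wt$. Require $W$ to commute with $c$ and with the generators on factors $1,3,5$. Require each $x_i$ to commute with the generators on factors $1,2,3$. Finally, impose
\begin{gather}
W_{t_1}W_{t_2}=W_{t_3},\qquad W_{t_l'}=s_lW_{t_1},\qquad W_{t_i''}=x_iW_{t_1},\label{hom}\\
W_{t_1}\text{ commutes with }FW_{t_2}F.\label{flip}
\end{gather}

To check condition (1), pick a point $g_\omega$ in each cell. Let $W=\sum_\omega e_{\omega\omega}\otimes g_\omega$ on factors $2,4$, and let $x=x^{(j)}$ on factor $4$. The normalized error tends to $0$ as $j\to\infty$, and each member occurs for infinitely many $j$.

\smallskip\noindent\textbf{Step II: extracting a representation.}
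Consider a solution with defect $\delta$. We may assume that the space is $\bigoplus_jH_j\otimes E_j$, with the signed permutations acting as prescribed.

The natural representations of the $K(N_j)$ are irreducible and inequivalent. So the Kazhdan property lets us assume that $W$ and the $x_i$ preserve the summands, and act trivially on factors $1,3,5$ and $1,2,3$ respectively. Conjugation by $c$ multiplies each off-diagonal entry of $W$, with respect to factor $2$, by a traceless shift on factor $3$. Hence we may also assume that on the $j$th summand
\[W=\sum_\omega e_{\omega\omega}\otimes W(\omega),\qquad W(\omega)\in U(\mb{C}^D\otimes E_j).\]
All of this costs $O(\delta)$.

Squared errors add over the summands, so we treat one summand and drop $j$. Write its defect as $\varepsilon\sqrt{NQQ'D}$. Let $f(g)$ be the value of $W$ on the cell of $g$. Since $\mu\leq2\nu$, the relations \eqref{hom} give
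\[f(g)f(h)=f(gh)+O(\varepsilon),\qquad f(s_lg)=(s_l\otimes1)f(g)+O(\varepsilon)\]
in mean square. By Lemma \ref{gh} there is a continuous representation $\pi$ of $SO(D)$, on a space $H'$, with $f=\pi+O(\varepsilon)$ in mean square. Then $\pi(s_l)=s_l\otimes1+O(\varepsilon)$.

In the same way, the last relation of \eqref{hom} shows that $x_i$ is within $O(\varepsilon\sqrt{NQQ'D})$ of $\pi(x_i^{(j)})$, tensored with the identity on the other factors. It remains to show that $\pi$ is a multiple of the standard representation, apart from a summand of dimension $O(\varepsilon^2)$.

\smallskip\noindent\textbf{Step III: identifying the representation.}
Let $\mc{B}$ be the algebra generated by $\pi$. Let $p\in\mc{B}$ be the isotypic projection for the natural representation of $K(D)$. Write $pH'=\mb{C}^D\otimes E'$ and $p\mc{B}p=\mb{M}_D\otimes\mc{B}_0$, so that $p\mc{B}'=1\otimes\mc{B}_0'$.

By the Kazhdan property there is a $K(D)$-intertwiner $\mb{C}^D\otimes E\to H'$ within $O(\varepsilon)$ of the identity. It has the form $1\otimes v$, and so $p=1+O(\varepsilon)$. Transfer \eqref{flip} by $v$. It then says that $(p\pi(g)p)_{13}$ and $(p\pi(h)p)_{23}$, acting on $\mb{C}^D\otimes\mb{C}^D\otimes E'$, commute up to $O(\sqrt D\varepsilon)$ in mean square.

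View the first operator on $\mb{C}^D\otimes H'$, where $H'$ contains legs $2$ and $3$. It commutes with $1\otimes\pi(h)$ up to the same error. Averaging over $h$ puts it near $\mb{M}_D\otimes\mc{B}'$. Now compress by $1\otimes p$ and cancel leg $2$. We find that $p\pi(g)p$ is within $O(\varepsilon)$ of $\mb{M}_D\otimes\mc{B}_0'$ in mean square.

The trace-preserving expectation onto $\mc{B}_0'$ maps $\mc{B}_0$ into its centre. Therefore $\pi(g)$ is within $O(\varepsilon)$, in mean square, of the fixed subspace $\mb{M}_D\otimes Z(\mc{B}_0)$ of $\mc{B}$. This subspace has dimension at most $D^2$ in each simple summand $\mb{M}_m$ of $\mc{B}$. By Schur orthogonality it captures, on average, a proportion at most $D^2/m^2$ of $\|\pi(g)\|_2^2$ in that summand.

So the irreducible summands of dimension $m\geq2D$ have total dimension $O(\varepsilon^2)$. The trivial summands do too, since they are orthogonal to $p$. For $D\geq10$, the only other irreducible representation of $SO(D)$ is the standard one. This completes the proof.
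\end{proof}

\section{A selective Lin's Theorem with witnesses}\label{lin}

Let $\Gamma$ be a finite graph. The selective Lin's Theorem of \cite{At} concerns unitaries, indexed by the vertices, which almost commute along the edges. It says that they are near unitaries which commute along the edges, provided $\Gamma$ is a pincushion graph. For the square this is false \cite{Io1}. The next theorem shows that, for every graph, it becomes true when the commutators are replaced by a suitable finite system. That is the case of the right-angled Artin group of $\Gamma$.

Let $G$ be a finitely presented group with generators $s_1,\dots,s_k$, and let $\mc{R}$ be a system. For a $k$-tuple $x$ of unitary matrices put
\[d_G(x)=\inf\frac{\max_i\|\tilde x_i-\pi(s_i)\|_2}{\sqrt{\dim H}},\qquad w_{\mc{R}}(x)=\inf\frac{\dfc(\tilde x,y)}{\sqrt{\dim H}}.\]
Here $\tilde x$ ranges over the multiples of $x$, acting on $H$. Also $\pi$ ranges over the finite-dimensional unitary representations of $G$, and $y$ over tuples of unitaries on $H$.

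\begin{thm}
For every finitely presented group $G$ there are a system $\mc{R}$ and a constant $C$ such that $C^{-1}d_G(x)\leq w_{\mc{R}}(x)\leq Cd_G(x)$ for all tuples $x$ of all sizes.
\end{thm}

\begin{proof}
The unitary representations of $G$ with algebraic entries form a computable family. It is dense in each dimension, because the real algebraic numbers form a real closed field. Let $\mc{R}$ certify it. The lower bound is condition (2). For the upper bound, let $\tilde x$ be near a member $\pi$. By condition (1), a multiple of $\pi$ has a witness $y$ with arbitrarily small normalized defect. Use this witness for the corresponding multiple of $\tilde x$.
\end{proof}

Theorem \ref{main} has content even for $1\times1$ matrices.

\begin{cor}\label{circle}
Let $\Theta$ be the closure of a computable sequence in the unit circle. There is a system $\mc{R}$ such that $w_{\mc{R}}(\theta)$ is comparable to the distance from $\theta$ to $\Theta$, for all $\theta$ in the circle.
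\end{cor}

\begin{proof}
Certify the sequence. The upper bound follows as above. For the lower bound, note that the spectrum of a direct sum of members lies in $\Theta$.
\end{proof}

There are only countably many systems, so the computability hypothesis in Theorem \ref{main} cannot be dropped. If $\Theta$ consists of $1$ and the points $e^{i/n}$ with $n$ in the halting set, then $w_{\mc{R}}$ is not computable. This recovers, for one fixed system, the undecidability of approximate matrix optimization that follows from \cite{MIP}.

\section{Approximation properties of right-angled Artin groups}\label{raag}

Call a character of a group \emph{Connes embeddable} if it is the trace of a homomorphism into a tracial ultraproduct of matrix algebras. For a stable group every such character is a pointwise limit of normalized finite-dimensional characters. This is how amenable traces of pincushion right-angled Artin groups are approximated in \cite{At}. Instability alone does not rule out such approximation, since a badly behaved approximate representation may have the same limiting character as a sequence of true ones. Theorem \ref{main} lets us record the instability in the character of a larger group. Below $\mb{F}_k$ denotes a free group.

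\begin{thm}
For some $k$ and $l$, the right-angled Artin group $(\mb{F}_k\times\mb{F}_k)*\mb{F}_l$ has a Connes embeddable character which is not a pointwise limit of normalized finite-dimensional characters.
\end{thm}

\begin{proof}
The use of controlled unitaries and spectral gap below follows Ioana \cite{Io1}. For special $N$ (see \S\ref{signed}) consider $\mb{C}^N\otimes\mb{C}^N\otimes(\mb{C}^2)^{\otimes N}$. Let $X_i,Z_i$ be the anticommuting Pauli matrices on the $i$th copy of $\mb{C}^2$. Let the tuple $a$ consist of the Kazhdan generators on the first factor and $U=\sum_ie_{ii}\otimes1\otimes X_i$. Let $b$ consist of those on the second factor and $\sum_i1\otimes e_{ii}\otimes Z_i$. Each entry of $a$ commutes with each entry of $b$ up to a normalized error of $2/\sqrt N$.

Let $\mc{R}$ certify the family of these pairs $(a,b)$, with $l$ auxiliary unknowns. By condition (1), letting $N\to\infty$, we get a homomorphism from $(\mb{F}_k\times\mb{F}_k)*\mb{F}_l$ into a matrix ultraproduct. Its character $\tau$ satisfies $\tau(p^*p)=0$ for all $p\in\mc{R}$.

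Suppose that $\tau$ is a limit of finite-dimensional characters. By condition (2), there is a direct sum $(a,b)$ of members, on a space $H$, which is $\delta$-close to a pair $(a',b')$ of mutually commuting tuples. Here $\delta/\sqrt{\dim H}$ is as small as we wish.

Let $\mc{B}$ be the algebra generated by $a'$. Every unitary $v\in\mc{B}'$ commutes with $a$ up to $O(\delta)$. By the Kazhdan property it is $O(\delta)$-close to an operator $v_0$ which acts trivially on the first factors and does not mix different values of $N$. Choose an index $i$ uniformly for each $N$, and let $X$ and $Z$ be the direct sums of the corresponding $X_i$ and $Z_i$. Then
\[\E\|v_0X-Xv_0\|_2^2=\|v_0U-Uv_0\|_2^2=O(\delta^2).\]
Averaging over $v$ shows that $X$ is within $O(\delta)$ of $\mc{B}$ in mean square. Likewise $Z$ is within $O(\delta)$ of the algebra generated by $b'$, which commutes with $\mc{B}$. But $XZ=-ZX$. Hence $\dim H=O(\delta^2)$, a contradiction.
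\end{proof}

Theorem \ref{main} corrects the tuple $x$, and says nothing about correcting the witnesses $y$. We leave the following problem open.

\begin{qn}
For which computable families can the certifying system be chosen so that its universal $C^*$-algebra is itself matricially tracially stable?
\end{qn}

\end{document}
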